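\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Haus}{\mathcal H}
\newcommand{\Cav}{\mathcal C}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\title[$C^0$-near-area anisotropic Bernstein theorem]
{A $C^0$-Perturbative Bernstein Theorem for Anisotropic Entire Minimal Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $2\le n\le7$, entire anisotropic minimal graphs over $\R^n$ are hyperplanes whenever the elliptic integrand is $C^0$-close to area on horizontal directions. The required closeness is of order $(\log\log(1/\lambda))^{-2}$, where $\lambda$ is the lower ellipticity constant on those directions. No upper bound on second derivatives enters. The proof rests on a Lipschitz regularity theorem for flat minimizers of convex integrands that need not be differentiable. An example shows that the rate is optimal for the underlying gradient estimate for graphs of dimension at least four.
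\end{abstract}

\maketitle

\section{Introduction}

By an \emph{integrand} on $\R^N$ we mean a convex, positively one-homogeneous function $\Phi$ that is positive away from the origin. It need not be even. It assigns to an oriented hypersurface $\Sigma$ the anisotropic area $\int_\Sigma\Phi(\nu)\,d\Haus^{N-1}$. We call $\Phi$ \emph{elliptic} if it is $C^2$ away from the origin and
\[
 \lambda(\Phi):=\min\{D^2\Phi(\nu)[\tau,\tau]:\ |\nu|=|\tau|=1,\ \tau\perp\nu\}>0 .
\]
For $N=n+1$, the graph of a function $u$ of $n$ variables is stationary exactly when
\begin{equation}\label{eq:pde}
 \diver\bigl(D\varphi(Du)\bigr)=0,\qquad \varphi(p):=\Phi(-p,1).
\end{equation}

The anisotropic Bernstein problem is to decide when all entire solutions of \eqref{eq:pde} are affine. For the area integrand this holds precisely for $n\le7$ \cite{Simons,BDG}. For arbitrary smooth elliptic integrands it holds for $n=2$ by Jenkins \cite{Jenkins} and for $n=3$ by Simon \cite{Simon77}, and it fails for $n=4$ by Mooney and Yang \cite{MY}. In the range $4\le n\le 7$, some restriction on $\Phi$ is therefore necessary.

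Simon \cite{Simon77} showed that $C^3(\Sph^n)$-closeness to area suffices for $n\le7$. Answering a question from \cite{MY}, Chen and Lan \cite{CL} lowered this to $C^2(\Sph^n)$, by combining a compactness argument with Figalli's regularity theorem \cite{Figalli}. Ji and Sheng \cite{JS} then proved that the Bernstein property for stable immersions is open in the $C^2$ topology. Under restrictions on the growth of $Du$, there are results in all dimensions by Du and Yang \cite{DY} and by Yang \cite{Yang}.

Each of these perturbation theorems controls $D^2\Phi$ from above and below on the whole sphere. We show that much less is needed. Let
\[
 \bar\Phi(\xi):=\Phi(\xi,0),\qquad \xi\in\R^n,
\]
be the restriction of $\Phi$ to horizontal directions. Call an integrand \emph{rigid} if each of its global perimeter minimizers with nonempty boundary is a halfspace. The Euclidean norm on $\R^n$ is rigid for $n\le7$; see \cite{Simons} and \cite[Chapter 17]{Giusti}.

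\begin{theorem}[Entire-graph $C^0$ Bernstein theorem]\label{thm:main}
For $2\le n\le7$ there is $\delta_n>0$ with the following property. Let $\Phi$ be an elliptic integrand on $\R^{n+1}$ and let $0<\lambda\le\min\{1,\lambda(\bar\Phi)\}$. If
\begin{equation}\label{eq:close}
 \|\bar\Phi-1\|_{C^0(\Sph^{n-1})}\le\frac{\delta_n}{\bigl(\log\log(e^e/\lambda)\bigr)^2},
\end{equation}
then every solution $u\in C^2(\R^n)$ of \eqref{eq:pde} is affine.

For every $n\ge2$, the same holds with $\bar\Phi-\Psi$ in place of $\bar\Phi-1$, where $\Psi$ is any rigid elliptic integrand on $\R^n$. The constant then depends on $\Psi$.
\end{theorem}

Smallness in $C^2(\Sph^n)$ gives \eqref{eq:close} with $\lambda=1/2$, so this contains the theorem of Chen and Lan (the case $n=1$ is trivial). Here the distance to area is measured in $C^0$ and only on the equator. Away from the equator, $\Phi$ is an arbitrary elliptic integrand. On the equator, $D^2\bar\Phi$ may be arbitrarily large. If the distance is a small number $\delta$, its least tangential eigenvalue may be as small as $\exp(-\exp(c_n/\sqrt\delta))$.

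The main tool is a regularity theorem that involves no derivatives of the integrand. For an integrand $\Phi$ on $\R^N$, $0<s\le\pi$ and $0<b\le e^{-e}$, put
\begin{align*}
 \beta_\Phi(s)&:=\min\{\Phi(\nu)+\Phi(\nu')-\Phi(\nu+\nu'):\ |\nu|=|\nu'|=1,\ \angle(\nu,\nu')\ge s\},\\
 I_\Phi(b)&:=\int_{\{\beta_\Phi<b\}}\log\log\frac1{\beta_\Phi(s)}\,ds\in[0,\infty].
\end{align*}
A set $E$ is \emph{$\eps$-flat} in the direction $e\in\Sph^{N-1}$ if
\[
 B_4\cap\{X\cdot e<-\eps\}\subset E\cap B_4\subset\{X\cdot e<\eps\}.
\]

\begin{theorem}[Flat minimizers are Lipschitz]\label{thm:lip}
Given $N=m+1\ge2$, $\Lambda\ge1$ and $0<\theta<\pi/2$, there is $A=A(m,\Lambda,\theta)$ with the following property. Let $\Phi$ be an integrand with $\Lambda^{-1}\le\Phi\le\Lambda$ on $\Sph^m$, and suppose that $I_\Phi(b)\le\theta/(24m)$ for some $0<b\le e^{-e}$. If $E$ is a $\Phi$-minimizer in $B_4$ that is $b^A$-flat in the direction $e_N$, then $E$ coincides in $B_1$ with the subgraph of a function with Lipschitz constant at most $\tan\theta$.
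\end{theorem}

The hypothesis holds for small $b$ as soon as $\log\log(1/\beta_\Phi)$ is integrable near $0$. For such integrands, which include all $\ell^p$ norms with $1<p<\infty$, a minimizing boundary is thus a Lipschitz graph near every point of its reduced boundary.

Theorem \ref{thm:lip} yields a gradient estimate, in every dimension, that is uniform among integrands within $C^0$-distance $\delta$ of area with $\lambda(\Phi)\ge\exp(-\exp(c/\sqrt\delta))$; see Corollary \ref{cor:flat}. Only the value of $c$ can be improved.

\begin{theorem}[Optimality of the rate]\label{thm:sharp}
Let $m\ge4$ and $L\ge1$. There is $C=C(m,L)$ such that, for every sufficiently small $\delta>0$, there are a smooth elliptic integrand $\Phi$ on $\R^{m+1}$ and a smooth solution $u$ of \eqref{eq:pde} in $B_4\subset\R^m$ with
\begin{gather*}
 \|\Phi-1\|_{C^0(\Sph^m)}\le\delta,\qquad \|\Phi-1\|_{C^1(\Sph^m)}\le C\sqrt\delta,\qquad
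 \lambda(\Phi)\ge\exp\bigl(-\exp(C/\sqrt\delta)\bigr),\\
 \sup_{B_4}|u|\le\delta,\qquad \sup_{B_{1/2}}|Du|>L .
\end{gather*}
\end{theorem}

To prove Theorem \ref{thm:lip}, we compare $E$ with the smallest Lipschitz subgraph of a given slope that contains it. The volume between the two sets controls the area on which the normal of $E$ is steeper than that slope. This area in turn controls, superlinearly, the corresponding volume for a slightly larger slope. The resulting De Giorgi iteration converges doubly exponentially, which is why it tolerates so weak a modulus of convexity. Compactness then shows that $\bar\Phi$ is rigid, and a blow-down passes from $\bar\Phi$ to $\Phi$.

Several of the ideas have precedents. The compactness scheme and the final bounded-slope argument follow \cite{CL}. The loss of one dimension by blow-down goes back to De Giorgi and Miranda for area (see \cite[Chapters 16--17]{Giusti}) and to Simon \cite{Simon77} in the anisotropic case. Comparison with translates comes from the Hilbert--Haar theory \cite[Chapter 1]{GiustiDM}. Gradient bounds without upper ellipticity are known for nonparametric problems \cite{FFM}, and Bellettini \cite{Bellettini} ran a De Giorgi iteration on the tilt of stable minimal hypersurfaces. The condition on $\beta_\Phi$ has the form of Levinson's $\log\log$ condition for subharmonic functions \cite{Domar}. Integrands with creases were used to construct singular minimizers by Mooney \cite{Mooney}.

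One question remains open. We do not know whether, for $4\le n\le7$, the right side of \eqref{eq:close} can be replaced by a constant independent of $\lambda$. The solutions in Theorem \ref{thm:sharp} are not entire, so they do not disprove this. They do show that such a statement cannot come from a gradient estimate uniform in $\Phi$, even under $C^1$-closeness.

Section \ref{sec:prelim} collects the variational facts we need, and Section \ref{sec:lip} proves Theorem \ref{thm:lip}. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\section{Variational Setting and Compactness}\label{sec:prelim}

Let $N=m+1$ and $\Lambda^{-1}\le\Phi\le\Lambda$ on $\Sph^m$. For a set $E$ of locally finite perimeter with outer normal $\nu_E$, write
\[
 P_\Phi(E;U)=\int_{U\cap\partial^*E}\Phi(\nu_E)\,d\Haus^m .
\]
We say that $E$ is a \emph{$\Phi$-minimizer} in an open set $\Omega$ if $P_\Phi(E;U)\le P_\Phi(F;U)$ whenever $E\triangle F\Subset U\Subset\Omega$. It is \emph{global} if $\Omega=\R^N$. The subgraph of a $C^2$ solution of \eqref{eq:pde} is calibrated by $D\Phi(-Du,1)$, so it is a minimizer in the cylinder over its domain \cite[Lemma 2.1]{CL}. The functional $P_\Phi$ is lower semicontinuous and satisfies the coarea formula. Applying the latter to $\chi_E+\chi_F$ gives
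\begin{equation}\label{eq:submod}
 P_\Phi(E\cup F;U)+P_\Phi(E\cap F;U)\le P_\Phi(E;U)+P_\Phi(F;U).
\end{equation}

Minimizers satisfy the usual density estimates, with constants depending only on $m$ and $\Lambda$; see the proof of \cite[Lemma 2.3]{CL}. We may therefore represent $E$ by the open set of points near which it has full measure. Then, for $B_{2r}(X)\subset\Omega$,
\begin{equation}\label{eq:density}
\begin{gathered}
 |E\cap B_r(X)|\ge c_0r^N\quad\text{if }X\in\overline E,\qquad
 |B_r(X)\setminus E|\ge c_0r^N\quad\text{if }X\notin E,\\
 \Haus^m(\partial^*E\cap B_r(X))\le C_0r^m .
\end{gathered}
\end{equation}

\begin{lemma}[Compactness]\label{lem:compact}
Let $\Phi_j$ and $\Psi$ be integrands with $\Phi_j\to\Psi$ uniformly on $\Sph^m$, and let $E_j$ be global $\Phi_j$-minimizers. A subsequence converges in $L^1_{\rm loc}$ to a global $\Psi$-minimizer $E$, and $\partial E_j\to\partial E$ locally in the Hausdorff sense. If $E$ is a halfspace with $0\in\partial E$ and $\eps>0$, then $E_j$ is $\eps$-flat for large $j$.
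\end{lemma}

\begin{proof}
The perimeter bound in \eqref{eq:density} gives an $L^1_{\rm loc}$ limit $E$. Let $F\triangle E$ be bounded. Choose a large ball $B$ such that, along a subsequence, the traces of $\chi_{E_j}$ on $\partial B$ converge in $L^1$ to that of $\chi_E$. Comparing $E_j$ with $(F\cap B)\cup(E_j\setminus B)$ gives $P_{\Phi_j}(E_j;B)\le P_{\Phi_j}(F;B)+o(1)$. Since $\Phi_j/\Psi\to1$ uniformly, lower semicontinuity yields $P_\Psi(E;B)\le P_\Psi(F;B)$. The other assertions follow from the volume bounds in \eqref{eq:density}.
\end{proof}

\begin{lemma}\label{lem:moser}
Let $\Phi$ be elliptic and let $E$ be a global $\Phi$-minimizer with $\partial E\ne\emptyset$. Suppose that there are $R_j\to\infty$ such that $E$ agrees in $B_{R_j}$ with the subgraph of an $L$-Lipschitz function over some hyperplane, where $L$ is independent of $j$. Then $E$ is a halfspace.
\end{lemma}

\begin{proof}
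Along a subsequence the normals of these hyperplanes converge to some $e$. Then $\angle(\nu_E,e)\le\arctan L$ almost everywhere, so $E$ is the subgraph of an entire Lipschitz function $v$ over $e^\perp$. For each $h$, the function $v(\cdot+h)-v$ is a bounded entire weak solution of a uniformly elliptic linear equation in divergence form. It is constant by the De Giorgi--Nash estimate \cite[Chapter 8]{GT}. Hence $v$ is affine.
\end{proof}

\section{Lipschitz Regularity of Flat Minimizers}\label{sec:lip}

Let $\Phi$, $E$ and $\theta$ be as in Theorem \ref{thm:lip}. Put $\beta=\beta_\Phi$ and $\eps=b^A$, with $A$ so large that $8\eps\le\sin(\theta/2)$. Constants depend only on $m,\Lambda,\theta$. We write $X=(x',x_N)$.

For $\theta/2\le\vartheta\le\theta$, define
\[
 K_\vartheta=\{h:\ h_N\le-|h'|\tan\vartheta\},\qquad G_\vartheta=(E\cap B_3)+K_\vartheta .
\]
The cone $K_\vartheta$ consists of the vectors within angle $\pi/2-\vartheta$ of $-e_N$. Thus $h\cdot\nu\le0$ whenever $h\in K_\vartheta$ and $\angle(\nu,e_N)\le\vartheta$. The set $G_\vartheta$ contains $E\cap B_3$ and decreases as $\vartheta$ increases. It is the open subgraph of a function $v$ with Lipschitz constant at most $\tan\vartheta$, and $|v|\le\eps$ for $|x'|\le5/2$.

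Suppose that $X=Y+h\in B_{5/2}\setminus E$ with $Y\in E\cap B_3$ and $h\in K_\vartheta$. Then $-\eps\le x_N\le\eps-|h|\sin\vartheta$, so $|h|\le1/4$. Consequently,
\begin{equation}\label{eq:union}
 G_\vartheta=\bigcup\{E+h:\ h\in K_\vartheta,\ |h|\le1/4\}\qquad\text{in }B_{5/2}.
\end{equation}

\begin{lemma}\label{lem:inner}
If $F\subset G_\vartheta$ and $G_\vartheta\setminus F\Subset B_{5/2}$, then $P_\Phi(G_\vartheta;B_{5/2})\le P_\Phi(F;B_{5/2})$.
\end{lemma}

\begin{proof}
All sets and perimeters are taken in $B_{5/2}$. Since $E$ is open, countably many translates $E_1,E_2,\dots$ suffice in \eqref{eq:union}. Let $F_0=F$ and $F_i=F_{i-1}\cup E_i$. As $E_i\setminus F_{i-1}\subset G_\vartheta\setminus F$, minimality gives $P_\Phi(E_i)\le P_\Phi(E_i\cap F_{i-1})$. By \eqref{eq:submod}, $P_\Phi(F_i)\le P_\Phi(F_{i-1})$. Now let $i\to\infty$ and use lower semicontinuity.
\end{proof}

Let $\mu_\vartheta$ be the restriction of $\Haus^m$ to $\{X\in\partial^*E:\ \angle(\nu_E(X),e_N)>\vartheta\}$.

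\begin{lemma}[Caccioppoli inequality]\label{lem:cacc}
For $0<s<\pi/2$ and $\eta\in C^1_c(B_2)$ with $0\le\eta\le1$,
\[
 \beta(s)\int\eta\,d\mu_{\vartheta+s}\le2\Lambda\int_{G_\vartheta\setminus E}|D\eta|\,dX .
\]
\end{lemma}

\begin{proof}
Write $G=G_\vartheta$ and $\omega=\eta(\chi_G-\chi_E)\ge0$. Then
\begin{equation}\label{eq:Domega}
 D\omega=-\eta\,\nu_G\,\Haus^m\llcorner\partial G+\eta\,\nu_E\,\Haus^m\llcorner\partial^*E+\chi_{G\setminus E}\,D\eta\,dX .
\end{equation}
The superlevel sets of $\chi_E+\omega$ at heights in $(0,1)$ are competitors for $E$. The coarea formula and the subadditivity of $\Phi$ therefore give
\begin{equation}\label{eq:cacc1}
 \int_{\partial^*E}\eta\,\Phi(\nu_E)\,d\Haus^m\le\int_{\partial G}\eta\,\Phi(\nu_G)\,d\Haus^m+\Lambda\int_{G\setminus E}|D\eta| .
\end{equation}

Let $\Phi'(\nu;\xi)$ denote the one-sided derivative of $\Phi$ at $\nu$ in the direction $\xi$. It is sublinear and $\Lambda$-Lipschitz in $\xi$, and zero-homogeneous in $\nu$. Define the sublinear function
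\[
 \Phi_\vartheta(\xi)=\sup\{\Phi'(\nu';\xi):\ |\nu'|=1,\ \angle(\nu',e_N)\le\vartheta\}.
\]
By convexity, $\Phi'(\nu';\nu)\le\Phi(\nu'+\nu)-\Phi(\nu')$. Hence $\Phi_\vartheta\le\Phi$ everywhere, and
\begin{equation}\label{eq:defect}
 \Phi(\nu)-\Phi_\vartheta(\nu)\ge\beta(s)\qquad\text{if }|\nu|=1\text{ and }\angle(\nu,e_N)>\vartheta+s .
\end{equation}

Set $\zeta(x')=\int\omega(x',t)\,dt\ge0$ and $n=(-Dv,1)$. Projecting the three terms of \eqref{eq:Domega} to $\R^m$ gives
\[
 (D\zeta,0)=-g\,dx'+\xi_1+\xi_2,\qquad g(x')=\eta(x',v(x'))\,n(x').
\]
A superscript $\rho$ will denote mollification at scale $\rho$. For small $\rho,t>0$, the subgraph of $v-t\zeta^\rho$ is admissible in Lemma \ref{lem:inner}. Differentiating at $t=0$, we find
\[
 0\le\int\Phi'\bigl(n;(D\zeta^\rho,0)\bigr)\,dx'
 \le\int\Bigl(\Phi'(n;-g^\rho)+\Phi_\vartheta(\xi_1^\rho)+\Lambda|\xi_2^\rho|\Bigr)dx' .
\]
As $\rho\to0$ we have $g^\rho\to g$ in $L^1$, and $\Phi'(n;-g)=-\Phi(g)$ by homogeneity. Applying Jensen's inequality to the other two terms, we obtain
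\[
 \int_{\partial G}\eta\,\Phi(\nu_G)\,d\Haus^m\le\int_{\partial^*E}\eta\,\Phi_\vartheta(\nu_E)\,d\Haus^m+\Lambda\int_{G\setminus E}|D\eta| .
\]
Add this to \eqref{eq:cacc1} and use \eqref{eq:defect}.
\end{proof}

Put $V(\vartheta,r)=|(G_\vartheta\setminus E)\cap B_r|$.

\begin{lemma}[Volume decay]\label{lem:decay}
Let $\theta/2\le\vartheta<\vartheta+2s\le\theta$, $1\le r'<r\le2$ and $d=r-r'$, and suppose that $\beta(s)>0$. There are $c_1,C_1>0$ such that $V(\vartheta,r)\le c_1(sd)^N$ implies
\[
 V(\vartheta+2s,r')\le\left(\frac{C_1V(\vartheta,r)}{d\,s^N\beta(s)}\right)^{1+1/m}.
\]
\end{lemma}

\begin{proof}
Let $\mu=\mu_{\vartheta+s}$. By Lemma \ref{lem:cacc},
\begin{equation}\label{eq:mu}
 \mu(B_{r'+d/2})\le\frac{C\,V(\vartheta,r)}{d\,\beta(s)} .
\end{equation}
Take $X\in(G_{\vartheta+2s}\setminus E)\cap B_{r'}$. Write $X=Y+h$ with $Y\in E\cap B_3$, $h\in K_{\vartheta+2s}$ and $0<|h|\le1/4$. For $\rho=\frac12|h|\sin s$ we have $B_{2\rho}(h)\subset K_{\vartheta+s}$. In particular $B_\rho(X)\subset G_\vartheta$, so \eqref{eq:density} gives $V(\vartheta,r)\ge c_0\min\{\rho,d\}^N$. If $c_1$ is small, this forces $|h|\le d/6$.

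By Fubini's theorem and \eqref{eq:density},
\[
 \int_{B_{2\rho}(h)}\bigl|\{Z\in E\cap B_\rho(Y):\ Z+z\notin E\}\bigr|\,dz
 \ge|E\cap B_\rho(Y)|\,|B_\rho(X)\setminus E|\ge c_0^2\rho^{2N}.
\]
Fix $z\in B_{2\rho}(h)$. Since $z\in K_{\vartheta+s}$, the product $z\cdot\nu_E$ can be positive only where $\angle(\nu_E,e_N)>\vartheta+s$. The integrand on the left is therefore at most
\[
 \int_0^1\int_{\partial^*E\cap B_\rho(Y+tz)}(z\cdot\nu_E)_+\,d\Haus^m\,dt\le2|h|\,\mu(B_{3|h|}(X)).
\]
It follows that $\mu(B_{3|h|}(X))\ge cs^N|h|^m$.

Thus every such $X$ is the center of a ball $B_R(X)\subset B_{r'+d/2}$ with $\mu(B_R(X))\ge cs^NR^m$. Vitali's covering lemma provides a disjoint subfamily, with radii $R_i$, such that
\[
 V(\vartheta+2s,r')\le C\sum_iR_i^N\le C\Bigl(\sum_iR_i^m\Bigr)^{N/m}\le C\bigl(s^{-N}\mu(B_{r'+d/2})\bigr)^{N/m}.
\]
Now apply \eqref{eq:mu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
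Let $q=1+1/(2m)$. For $k\ge0$, let $t_k$ be the length of $\{s:\beta(s)<b^{q^k}\}$. If $\beta(s)<b$, the number of indices $k$ with $\beta(s)<b^{q^k}$ is at most
\[
 1+\frac{\log\log(1/\beta(s))-\log\log(1/b)}{\log q}\le3m\log\log\frac1{\beta(s)},
\]
because $\log\log(1/b)\ge1\ge\log q\ge1/(3m)$. Hence $\sum_k t_k\le3mI_\Phi(b)\le\theta/8$. Set
\[
 s_k=t_k+2^{-k-4}\theta,\qquad\theta_k=\frac\theta2+2\sum_{i<k}s_i\le\theta,\qquad V_k=V(\theta_k,1+2^{-k}).
\]
Since $\beta$ is nondecreasing, $\beta(s_k)\ge b^{q^k}$. Also $b\le e^{-e}$ and $k+1\le Cq^k$, so any factor $C^{k+1}$ is at most $b^{-C'q^k}$. By Lemma \ref{lem:decay}, there is $A_1$ such that
\[
 V_k\le b^{A_1q^k}\quad\Longrightarrow\quad V_{k+1}\le\bigl(b^{-A_1q^k}V_k\bigr)^{1+1/m}.
\]
The number $A_2=2(m+1)A_1$ satisfies $(A_2-A_1)(1+1/m)=qA_2$. Flatness gives $V_0\le Cb^A\le b^{A_2}$ for large $A$. By induction, $V_k\le b^{A_2q^k}$ for all $k$.

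Since $G_\theta\subset G_{\theta_k}$, we conclude that $V(\theta,1)=0$. As $G_\theta$ is open, \eqref{eq:density} shows that $E=G_\theta$ in $B_1$.
\end{proof}

\begin{corollary}\label{cor:flat}
For every elliptic integrand $\Psi$ on $\R^N$ there are $\delta_0,\eps_0>0$ with the following property. Let $\Phi$ be elliptic, let $0<\lambda\le\min\{1,\lambda(\Phi)\}$, and suppose that
\begin{equation}\label{eq:close2}
 \|\Phi-\Psi\|_{C^0(\Sph^m)}\le\delta_0\bigl(\log\log(e^e/\lambda)\bigr)^{-2}.
\end{equation}
If a $\Phi$-minimizer in $B_4$ is $\eps_0$-flat in a direction $e$, then it agrees in $B_1$ with the subgraph of a $1$-Lipschitz function over $e^\perp$.
\end{corollary}

\begin{proof}
The function $\Phi-\lambda|\cdot|$ is convex and one-homogeneous, hence subadditive. Therefore
\[
 \beta_\Phi(s)\ge\lambda\bigl(2-2\cos(s/2)\bigr)\ge\lambda s^2/5 .
\]
Let $\delta$ be the left side of \eqref{eq:close2}, and put $\lambda_0=\min\{1,\lambda(\Psi)\}$ and $s_0=(40\delta/\lambda_0)^{1/2}$. We may assume $s_0\le1$. For $s\ge s_0$,
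\[
 \beta_\Phi(s)\ge\beta_\Psi(s)-4\delta\ge\lambda_0s^2/10 .
\]
For $s<s_0$, we use $\log\log(5/(\lambda s^2))\le\log\log(e^e/\lambda)+\log\log(5e/s^2)$. With $s_1=\max\{s_0,(10b/\lambda_0)^{1/2}\}$, these bounds give, for small $b$,
\[
 I_\Phi(b)\le s_0\log\log(e^e/\lambda)+\int_0^{s_1}\log\log\frac{100e}{\lambda_0s^2}\,ds .
\]
By \eqref{eq:close2}, both $s_0$ and the first term are at most $(40\delta_0/\lambda_0)^{1/2}$. Hence $I_\Phi(b)\le\pi/(96m)$ when $b$ and $\delta_0$ are small in terms of $\Psi$ alone. After a rotation, Theorem \ref{thm:lip} applies with $\theta=\pi/4$ and gives the claim with $\eps_0=b^A$.
\end{proof}

\section{Rigidity of Global Minimizers and Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proposition}\label{prop:stable}
Let $\Psi$ be elliptic and rigid. After decreasing $\delta_0=\delta_0(\Psi)$, every elliptic $\Phi$ satisfying \eqref{eq:close2} is rigid.
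\end{proposition}

\begin{proof}
For small $\delta_0$, every global $\Phi$-minimizer $E$ with $0\in\partial E$ is $\eps_0$-flat in some direction. Otherwise, Lemma \ref{lem:compact} would produce from a sequence of counterexamples a global $\Psi$-minimizer that has $0$ on its boundary and is not a halfspace. Now apply Corollary \ref{cor:flat} to $E/R$ for every $R>0$, and then Lemma \ref{lem:moser}.
\end{proof}

To pass from $\bar\Phi$ to $\Phi$ we use the classical one-sided gradient estimate \cite{BDM,Simon76}. We recall its proof to make clear that $C^2$ regularity of $\Phi$ suffices.

\begin{lemma}\label{lem:gradient}
Let $n\ge2$, let $\Phi$ be elliptic, and let $u\in C^2(\R^n)$ solve \eqref{eq:pde}. Put $W=\sqrt{1+|Du|^2}$. There is $C=C(n,\Phi)$ such that, for all $x_0$ and $R>0$,
\[
 \log W(x_0)\le C\Bigl(1+R^{-1}\sup_{B_{3R}(x_0)}\bigl(u-u(x_0)\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
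Normalize $x_0=0$, $u(0)=0$ and $R=1$, and put $M=\sup_{B_3}u$ and $w=\log W$. Let $\Sigma$ be the graph, $\mathrm{II}$ its shape operator, and $P=D^2\Phi(\nu)|_{T\Sigma}$. Test the weak equation for $\partial_ku$ with $\phi\,\partial_ku$ and sum over $k$. This gives the Jacobi identity
\[
 \int_\Sigma P\nabla w\cdot\nabla\phi+\bigl(P\nabla w\cdot\nabla w+\operatorname{tr}(P\,\mathrm{II}^2)\bigr)\phi=0,\qquad\phi\in C_c^1(\Sigma).
\]
Thus $w\ge0$ is a subsolution, and the choice $\phi=f^2$ gives
\begin{equation}\label{eq:stab}
 \int_\Sigma\bigl(|\nabla w|^2+|\mathrm{II}|^2\bigr)f^2\le C\int_\Sigma|\nabla f|^2 .
\end{equation}
The Michael--Simon inequality \cite{MS} for $f^2$, combined with \eqref{eq:stab}, yields $\|f\|_{2n/(n-1)}^2\le C\|f\|_2\|\nabla f\|_2$. Moser iteration then gives
\[
 w(0)\le C\int_{\Sigma\cap B_1^{n+1}}w\le C\int_{B_1\cap\{|u|<1\}}wW\,dx .
\]
Next, test \eqref{eq:pde} with $\eta\,w\min\{(u+1)_+,2\}$, where $\eta\in C_c^1(B_2)$ is a cutoff equal to $1$ on $B_1$. We have $|D\varphi|\le C$, $D\varphi(Du)\cdot Du\ge cW-C$, $w\le W$ and $|Dw|\le W|\nabla w|$. Hence
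\[
 \int_{B_1\cap\{|u|<1\}}wW\,dx\le C\int_{B_2\cap\{u>-1\}}(w+|Dw|)\,dx\le C\int_{\Sigma\cap(B_2\times[-1,M])}(1+|\nabla w|).
\]
The last cylinder is covered by $C(1+M)$ unit balls. By \eqref{eq:density} and \eqref{eq:stab}, each of them contributes at most $C$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $n\ge2$ and let $\Phi$ be an elliptic integrand on $\R^{n+1}$. If $\bar\Phi$ is rigid, then every solution $u\in C^2(\R^n)$ of \eqref{eq:pde} is affine.
\end{proposition}

\begin{proof}
Suppose that $u$ is not affine. Normalize $u(0)=0$ and let $E$ be the subgraph of $u$. By Lemma \ref{lem:moser}, $Du$ is unbounded. Apply Lemma \ref{lem:gradient} to $u$, and also to $-u$, which solves the equation for a reflected integrand. We obtain
\begin{equation}\label{eq:growth}
 R^{-1}\sup_{B_R}u\to+\infty,\qquad R^{-1}\inf_{B_R}u\to-\infty\qquad\text{as }R\to\infty .
\end{equation}
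By Lemma \ref{lem:compact}, $E/R_j$ converges to a global minimizer $F$ for some $R_j\to\infty$. By \eqref{eq:growth}, $\partial F$ meets $\overline{B_1^n}\times\{t\}$ for every $t\in\R$.

The sets $F+te_{n+1}$ increase with $t$. As $t\to\pm\infty$, they converge to cylinders $F_\pm\times\R$ with
\[
 F_-\times\R\subset F\subset F_+\times\R .
\]
By Lemma \ref{lem:compact}, both cylinders are global $\Phi$-minimizers with nonempty boundary. Let $F'\triangle F_\pm\Subset U\Subset\R^n$. Replacing $F_\pm$ by $F'$ at heights $|t|<T$ gives
\[
 2T\,P_{\bar\Phi}(F_\pm;U)\le2T\,P_{\bar\Phi}(F';U)+C|F'\triangle F_\pm| .
\]
Letting $T\to\infty$, we see that $F_\pm$ are global $\bar\Phi$-minimizers. They are therefore halfspaces, and they are parallel because they are nested.

It follows that $F/R$ tends to a halfspace as $R\to\infty$. By a diagonal argument, so does $E/R_j'$ for some $R_j'\to\infty$. For large $j$, Corollary \ref{cor:flat} with $\Psi=\Phi$ applies to $E/R_j'$. By Lemma \ref{lem:moser}, $E$ is a halfspace, which is a contradiction.
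\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Psi$ be a rigid elliptic integrand on $\R^n$. For $n\le7$ we may take $\Psi=|\cdot|$. Choose $\delta_n=\delta_0(\Psi)$ as in Proposition \ref{prop:stable}. Then $\bar\Phi$ is rigid, and Proposition \ref{prop:reduction} completes the proof.
\end{proof}

\section{Optimality of the Rate}\label{sec:sharp}

We first work in three variables with a polyhedral approximation of area whose faces have width of order $\sqrt\delta$. At each step, the slope of the solution moves to the next face inside a much smaller cube, at the cost of a small error in the equation. A fourth variable then absorbs the error.

The first lemma describes the passage from one face to the next. We use coordinates $(t,y)\in\R\times\R^2$, and $|\cdot|_1$, $|\cdot|_\infty$ denote the $\ell^1$ and $\ell^\infty$ norms in $y$.

\begin{lemma}\label{lem:core}
Let $\kappa=1/10$ and $Q=(-\kappa/2,\kappa/2)^3$. There are a Lipschitz function $\psi:\R^3\to[0,2\kappa]$, a set $\Cav$ with $Q\subset\Cav\subset(-1,1)\times(-3,3)^2$, and fields $\tau,\tau^0:\R^3\to[-1,1]^2$ with the following properties.
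\begin{enumerate}
\item[(a)] $\partial_t\chi_\Cav+\diver_y\tau=0$ in the sense of distributions, and $\tau=0$ on $\Cav$.
\item[(b)] $\partial_t\psi\ge|D_y\psi|_1$ a.e.\ in $\Cav$, and $\partial_t\psi\le|D_y\psi|_1=\tau\cdot D_y\psi$ a.e.\ outside $\Cav$.
\item[(c)] $\tau^0\cdot D_y\psi=|D_y\psi|_1$ a.e., and each $\partial_{y_i}\tau^0_i$ is bounded.
\item[(d)] $\partial_{y_i}\psi=\partial_{y_i}\tau_i=\partial_{y_i}\tau^0_i=0$ in $\{|y_i|>3\}$ for $i=1,2$.
\item[(e)] $0\le\partial_t\psi\le\chi_{\{|t|<1\}}$ and $|D_y\psi|_1\le1$. On $Q$ we have $\psi=t+\kappa$ and $\tau^0=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z_1=(y_1+y_2)/2$ and $z_2=(y_2-y_1)/2$, so that $\partial_{z_1}=(1,1)$ and $\partial_{z_2}=(-1,1)$. Define
\begin{align*}
 S_1(y)&=(z_1-|z_2-\kappa|)_+=\bigl(\min\{y_1+\kappa,\ y_2-\kappa\}\bigr)_+,\\
 S_2(y)&=(z_2-|z_1+\kappa|)_+=\bigl(\min\{-y_1-\kappa,\ y_2+\kappa\}\bigr)_+,\\
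 S(y)&=S_1(y)+S_1(-y)-S_2(y)-S_2(-y).
\end{align*}
The four terms are nonzero on disjoint quadrants, arranged as a pinwheel around the square $\{|y|_\infty\le\kappa\}$, on which $S=0$. Let $\bar t$ be the truncation of $t$ to $[-1,1]$, and set
\[
 \psi=\min\{2\kappa,\ (\bar t+S+\kappa)_+\}.
\]
Then $D\psi=0$ a.e.\ outside the band $\{|\bar t+S|<\kappa\}$. Where $\partial_{y_i}S\ne0$ we have $|y_i|\le|S|+\kappa$. This gives the statements about $\psi$ in (d) and (e).

Let $\omega:\R\to[-1,1]$ be odd and Lipschitz, with $\omega=0$ on $[0,\kappa/2]$ and $\omega=1$ on $[\kappa,\infty)$. Set
\[
 \tau^0_1=\begin{cases}\sgn y_2,&|y_2|>\kappa,\\-\omega(y_1),&|y_2|<\kappa,\end{cases}
 \qquad
 \tau^0_2=\begin{cases}\sgn y_1,&|y_1|>\kappa,\\\omega(y_2),&|y_1|<\kappa.\end{cases}
\]
In each of the four quadrants, $\tau^0_i\,\partial_{y_i}S=|\partial_{y_i}S|$. The assertions about $\tau^0$ follow.

For $|t|>1$, put $\tau=(\sgn y_2,\sgn y_1)$. There $|S|>1-\kappa$ on the band, so $|y_1|,|y_2|>\kappa$ and $\tau=\tau^0$ on the band. Hence (b) holds for these $t$.

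To treat $|t|<1$, let $h(s)$ be the truncation of $s/2$ to $[-\kappa,\kappa]$. The map
\[
 z\mapsto(Z_1,Z_2)=(z_1+h(z_2),\ z_2-h(z_1))
\]
is a bi-Lipschitz homeomorphism of $\R^2$. Define
\[
 \Cav=\{|Z_1|<1-t,\ |Z_2|<1+t\}.
\]
Then $Q\subset\Cav$, and $|y|_\infty=|z_1|+|z_2|\le2+2\kappa$ on $\Cav$.

Each $t$-slice of $\Cav$ has four corners, the points with $(Z_1,Z_2)=(\pm(1-t),\pm(1+t))$. From each corner draw the ray with direction $\pm\partial_{z_1}\pm\partial_{z_2}$, using the same signs. These rays are parallel to the $y$-axes, and both $|Z_1|$ and $|Z_2|$ increase along them. They divide the exterior of the slice into four regions
\[
 \Omega_1^\pm\subset\{\pm Z_1\ge1-t\},\qquad\Omega_2^\pm\subset\{\pm Z_2\ge1+t\}.
\]
Set $\tau=\pm\partial_{z_1}$ on $\Omega_1^\pm$, $\tau=\mp\partial_{z_2}$ on $\Omega_2^\pm$, and $\tau=0$ on $\Cav$.

The field $(\chi_\Cav,\tau)$ is piecewise constant, and its jump across each interface is tangent to that interface. Indeed, up to sign, the jump is $\partial_t\mp\partial_{z_1}$ across $\{\pm Z_1=1-t\}$ and $\partial_t\pm\partial_{z_2}$ across $\{\pm Z_2=1+t\}$. Across a ray it is parallel to the ray, and across $\{t=\pm1\}$ it has no $t$-component. This proves (a). The statement about $\tau$ in (d) holds because all corners lie in $\{|y|_\infty<3\}$.

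On the band we have $\partial_t\psi=1\ge|D_yS|_1$ for $|t|<1$. To finish (b), it remains to check that $\tau\cdot D_yS=1$ on the band outside $\Cav$. The map $(t,z_1,z_2)\mapsto(-t,-z_2,z_1)$ permutes the four regions cyclically, and it reverses the signs of both $S$ and $\tau$. We may therefore work in $\Omega_1^+$, where we must show that $\partial_{z_1}S=1$. Note that
\[
 S=-|z_2|+|z_1+\kappa\sgn z_2|\qquad\text{on }\{S<0\}.
\]
If $z_1>\kappa$, then almost everywhere either $S_1>0$ or $S<0$, and $\partial_{z_1}S=1$ in both cases. If $z_1\le\kappa$, then $1-t\le Z_1\le2\kappa$, so $S<\kappa-t\le-7\kappa$ on the band. Hence $|z_2|>7\kappa$ and $z_1+\kappa\sgn z_2=Z_1>0$. Again $\partial_{z_1}S=1$.
\end{proof}

Fix $L\ge1$ and a small $\gamma>0$. Constants below may depend on $L$ and $m$, but not on $\gamma$ or $j$. Put $a_j=(2j+1)\gamma$, and let $J$ be the least integer with $a_{J-1}\ge L+1$. For $0\le j\le J$, let $\ell_j$ be the affine function that agrees with $\sqrt{1+s^2}$ at $s=a_{j-1}$ and $s=a_j$. Then
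\[
 \ell_{j+1}(s)-\ell_j(s)=g_j(s-a_j),\qquad c\gamma\le g_j\le2\gamma .
\]
Set $\eps_j=\gamma^{10^{j+1}}$, $w_j=\eps_j^{1/2}$ and $Q_j=(-w_j,w_j)^3$. For $p\in\R^3$, define
\[
 H(p)=|p_2|+|p_3|,\qquad f(p)=\max_{0\le j\le J}\bigl(\ell_j(p_1)+\eps_jH(p)\bigr).
\]

\begin{lemma}\label{lem:drift}
There are a Lipschitz function $U$ and a bounded vector field $\sigma$ on $\R^3$ such that $\sigma\in\partial f(DU)$ a.e.,
\[
 |\diver\sigma|\le\gamma^3,\qquad|U|\le\gamma^3,\qquad-\gamma\le\partial_1U\le a_J,\qquad H(DU)\le\gamma,
\]
and $\partial_1U\ge L+1$ on $Q_J$.
\end{lemma}

\begin{proof}
Let $q_0=0$ and $q_{j+1}=a_j+\eps_j^2$. Start with $U=0$ and $\sigma=0$. Suppose inductively that, for some $j<J$,
\begin{equation}\label{eq:induct}
 DU=(q_j,0,0),\qquad\sigma=(\ell_j',0,0)\qquad\text{on }Q_j .
\end{equation}
We modify $U$ and $\sigma$ in $Q_j$ so that \eqref{eq:induct} holds for $j+1$. Write $\eps=\eps_j$, $\eps'=\eps_{j+1}$, $w=w_j$, $g=g_j$ and $d=a_j-q_j\in[\gamma,2\gamma]$. Put
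\[
 \rho=\frac{\eps(\eps-\eps')}{g},\qquad t=\frac{x_1}\eps,\qquad y=\frac{(x_2,x_3)}\rho .
\]
Then $\eps^2\le\rho\le C\eps^2/\gamma$, and in particular $3\rho<w/4$. We regard the objects of Lemma \ref{lem:core} as functions and sets in the variable $x$.

\emph{The new function.} Let $\phi$ be even, equal to $1$ on $[0,w/2]$, linear on $[w/2,3w/4]$, and zero beyond $3w/4$. We add to $U$ the function
\[
 v=\phi(x_1)\phi(x_2)\phi(x_3)\,V,\qquad V=\eps d\,(\bar t+1)+\eps^3\psi .
\]
We have $0\le V\le C\gamma\eps$, and the choice of $\rho$ gives
\begin{equation}\label{eq:balance}
 (\eps-\eps')H(DV)=g\eps^2|D_y\psi|_1 .
\end{equation}
The new gradient $p=(q_j,0,0)+Dv$ satisfies
\begin{equation}\label{eq:range}
 q_j-C\eps^{1/2}\le p_1\le a_j+\eps^2,\qquad H(p)\le C\eps^{1/2}.
\end{equation}
For $i<j$, since $\eps_{j-1}^2=\eps^{1/5}$,
\[
 \ell_j(p_1)-\ell_i(p_1)\ge g_{j-1}(p_1-a_{j-1})\ge c\gamma(\eps^{1/5}-C\eps^{1/2})\ge\eps_iH(p).
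\]
For $i>j+1$ we have $\ell_i(p_1)\le\ell_{j+1}(p_1)$ and $\eps_i\le\eps'$. The maximum defining $f(p)$ is thus attained at the index $j$ or $j+1$, that is,
\begin{equation}\label{eq:twofaces}
 f(p)=\ell_j(p_1)+\eps'H(p)+\max\{(\eps-\eps')H(p),\ g(p_1-a_j)\}.
\end{equation}
As a function on $\R^3$, the right side lies below $f$. Any of its subgradients at $p$ is therefore a subgradient of $f$.

\emph{The new field.} Choose even, nonnegative, $C/w$-Lipschitz functions $\alpha_1,\alpha_2$ with $\alpha_1+\alpha_2\le1$, such that $\alpha_1=1$ on $[0,w/4]$, $\alpha_2=1$ on $[w/2,3w/4]$, and $\alpha_1(w)=\alpha_2(w)=0$. Put
\[
 \hat\tau_i=\alpha_1(x_{i+1})\,\tau_i-\alpha_2(x_{i+1})\sgn x_{i+1},\qquad i=1,2,
\]
and define $\hat\tau^0$ from $\tau^0$ in the same way. In $Q_j$, set
\[
 \sigma=\bigl(\ell_j'+g\chi_\Cav,\ (\eps-\eps')\hat\tau+\eps'\hat\tau^0\bigr).
\]
The normal component of $\sigma$ on $\partial Q_j$ is unchanged. Since $(\eps-\eps')/\rho=g/\eps$, properties (a), (c) and (d) give
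\[
 |\diver\sigma|\le C\eps/w+C\eps'/\rho\le C\eps^{1/2}\le\gamma^3\qquad\text{in }Q_j .
\]

\emph{The subgradient relation.} By (d), $p_{i+1}$ is a nonnegative multiple of $\partial_{y_i}\psi$ where $|x_{i+1}|<w/4$. It is a nonpositive multiple of $x_{i+1}$ where $w/2<|x_{i+1}|<3w/4$, and it vanishes elsewhere. By (b) and (c), it follows that $\hat\tau^0\cdot(p_2,p_3)=H(p)$ a.e., and that $\hat\tau\cdot(p_2,p_3)=H(p)$ a.e.\ outside $\Cav$. Also $H(p)\ge\phi(x_1)\phi(x_2)\phi(x_3)H(DV)$.

It remains to identify the larger term in the maximum in \eqref{eq:twofaces}. For $|t|>1$ we have $p_1<a_j$, so the first term is the larger. For $|t|<1$ and outside $\Cav$, (b) and \eqref{eq:balance} give
\[
 g(p_1-a_j)\le\phi(x_2)\phi(x_3)\,g\eps^2\partial_t\psi\le(\eps-\eps')H(p).
\]
In $\Cav$ we have $v=V$ and $\hat\tau=0$, and the same facts give
\[
 g(p_1-a_j)=g\eps^2\partial_t\psi\ge(\eps-\eps')H(p).
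\]
Hence $\sigma\in\partial f(p)$ a.e.\ in $Q_j$.

Finally, $w_{j+1}=\eps^5$ is less than $\kappa\min\{\eps,\rho\}/2$, so $Q_{j+1}$ lies in the rescaled cube $Q$. By (e), \eqref{eq:induct} holds for $j+1$. After $J$ steps, the stated bounds follow from \eqref{eq:range}, from $\sum_j C\gamma\eps_j\le\gamma^3$, and from $q_J\ge L+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $3\gamma^2=\delta$. Regard $f$ and $U$ as functions on $\R^m$ that depend only on the first three variables. Each chord $\ell_j$ lies at most $\gamma^2/2$ above the parallel tangent line of $\sqrt{1+s^2}$. Hence $f(p)=\max_{\zeta\in\mathcal Z}\zeta\cdot(-p,1)$ for a finite set $\mathcal Z$ of vectors with $|\zeta|\le1+\gamma^2$. Define
\[
 \Phi_0(\xi)=\max\Bigl\{(1-\gamma^2)|\xi|,\ \max_{\zeta\in\mathcal Z}\zeta\cdot\xi\Bigr\}+\gamma^2|\xi_4|,
 \qquad\varphi_0(p)=\Phi_0(-p,1).
\]
Then $|\Phi_0-1|\le2\gamma^2$ on $\Sph^m$, and $\varphi_0(p)\ge f(p)+\gamma^2|p_4|$. Equality holds at $p=DU$, because there $f(p)\ge\sqrt{1+p_1^2}\ge(1-\gamma^2)\sqrt{1+|p|^2}$.

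The field $(\sigma,-x_4\diver\sigma,0,\dots,0)$ is divergence free. Its fourth component is at most $\gamma^2/2$ in absolute value on $B_4$. For every Lipschitz function $\tilde u$ that equals $U$ on $\partial B_4$, we therefore have
\begin{equation}\label{eq:pin}
 \int_{B_4}\bigl(\varphi_0(D\tilde u)-\varphi_0(DU)\bigr)\ge\frac{\gamma^2}2\int_{B_4}|\partial_4(\tilde u-U)|\ge c\gamma^2\|\tilde u-U\|_{L^1(B_4)} .
\end{equation}

Put $\lambda=w_J^5$. Average $\Phi_0$ against a smooth kernel on $SO(m+1)$ concentrated near the identity, and add $\lambda|\cdot|$. This produces a smooth integrand $\Phi$ with $\lambda(\Phi)\ge\lambda$ and $|\Phi-\Phi_0|\le2\lambda$ on $\Sph^m$. Thus $\|\Phi-1\|_{C^0}\le\delta$. For unit $\nu$, convexity gives $|D\Phi(\nu)|\le1+\delta$, while $D\Phi(\nu)\cdot\nu\ge1-\delta$. Hence $|D\Phi(\nu)-\nu|^2\le5\delta$, which is the $C^1$ bound. Since $J\le C/\gamma$, we also have $\log\log(1/\lambda)\le C/\sqrt\delta$.

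Let $U^*$ be a mollification of $U$ with $\|U^*-U\|_{W^{1,1}(B_4)}\le\lambda$. Smooth data on a sphere satisfy the bounded slope condition. So $\int_{B_4}\varphi(Du)$ has a Lipschitz minimizer $u$ with boundary values $U^*$ \cite[Chapter 1]{GiustiDM}. This function is a smooth solution of \eqref{eq:pde} in $B_4$ by De Giorgi--Nash and Schauder theory, and $|u|\le\gamma^3$ by the maximum principle.

Minimality gives $\int\varphi(Du)\le\int\varphi(DU^*)\le C$. For $\tilde u=u+U-U^*$, the left side of \eqref{eq:pin} is then at most $C\lambda$. Consequently,
\[
 \|u-U\|_{L^1(B_4)}\le Cw_J^5/\gamma^2 .
\]
If $|Du|\le L$ in $B_{1/2}$, then $\partial_1(U-u)\ge1$ on $Q_J\times(-r,r)^{m-3}\subset B_{1/2}$, where $r=1/(4\sqrt m)$. This gives $\|u-U\|_{L^1(B_4)}\ge cw_J^4$. Since $w_J\le\gamma^5$, the two bounds are incompatible for small $\gamma$.
\end{proof}

\end{document}
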